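\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Classification of Hubbard-type lattice models\\
with a nontrivial local conserved charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fermions and bosons with any number of flavors on $\Z^d$, with
arbitrary hopping and pair potential of finite range. We prove that the XXZ
chain and the Hubbard chain are the only interacting models in this class with
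a number-conserving local charge besides the energy and the flavor generators.
The classification is unchanged if charges may have superexponentially
decaying tails. For $d\ge2$ we also obtain restrictions on charges with slower
decay.
\end{abstract}

\medskip\noindent\textit{2020 Mathematics Subject Classification:}
82B23, 81Q80, 81U10, 39A12

\section{Introduction}

The two classical solvable models of interacting particles on a lattice are
one-dimensional. The Heisenberg chain was solved by Bethe \cite{Be} in 1931,
and his method extends to the XXZ chain, which describes impenetrable particles
with a nearest-neighbor interaction. The Hubbard chain was solved by Lieb and
Wu \cite{LW} in 1968. Both have local conserved charges beyond the obvious
ones; see Shastry \cite{Sha} and Grabowski and Mathieu \cite{GM}. These charges
have long been expected to disappear if one raises the dimension, lengthens
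the hopping or the interaction, or changes the statistics. Choy and Haldane
\cite{CH} showed that the Bethe ansatz fails for the bosonic and
many-flavor Hubbard chains, but the failure of an ansatz does not by itself
exclude conserved charges.

Proofs of absence began with Shiraishi's work \cite{Sh1} on the XYZ chain in a
field. His method led to classifications of spin-$1/2$ chains with symmetric
interactions between nearest \cite{SCS} and next-nearest \cite{Sh2} neighbors,
and to a general test for spin chains by Hokkyo \cite{Ho}. Shiraishi and Tasaki
\cite{ST} treated the nearest-neighbor XYZ model for $d\ge2$. The results
closest to ours are those of Futami \cite{Fu} on the Hubbard model for $d\ge2$
and of Sanatani and Shiraishi \cite{SS} on the Bose--Hubbard chain. Both assume
nearest-neighbor hopping and an on-site interaction. De Roeck, Hannani and
Mehta \cite{DHM} reach arbitrary finite range for almost every spin
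Hamiltonian in suitable families, without identifying the exceptions. All
these results concern strictly local charges, and the case of charges with
tails is raised as an open question in \cite{DHM}.

In this paper we decide the question for every Hamiltonian of the form
\begin{equation}\label{H}
H=\sum_{x,a,\alpha}t(a)\,c^*_{x,\alpha}c_{x+a,\alpha}
+\frac12\sum_{x,y,\alpha,\beta}v(x-y)\,
c^*_{x,\alpha}c^*_{y,\beta}c_{y,\beta}c_{x,\alpha}.
\end{equation}
Here $x,y,a\in\Z^d$, $d\ge1$, the flavors $\alpha,\beta$ run over
$\{1,\dots,M\}$, and the particles are bosons or fermions. The hopping $t$ is
finitely supported, $t(-a)=\overline{t(a)}$, $t(0)=0$, and $\supp t$ generates
$\Z^d$, so that the lattice is connected. The potential $v$ is real, even and
finitely supported. We also allow a hard core, $v(0)=\infty$. For fermions
with $M=1$ the value $v(0)$ plays no role, and we set it to $0$. We call the
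particles \emph{impenetrable} if $v(0)=\infty$ or if they are fermions with
$M=1$.

The $n$-particle space $\Hil_n$ consists of the square summable functions of
$X=(x_1,\dots,x_n)\in(\Z^d)^n$ with values in $(\C^M)^{\otimes n}$ that are
symmetric or antisymmetric under simultaneous permutations of positions and
flavors. On this space
\[
(Hu)(X)=\sum_{j,a}t(a)\,u(x_1,\dots,x_j+a,\dots,x_n)
+\sum_{i<j}v(x_i-x_j)\,u(X).
\]
If $v(0)=\infty$, the functions are required to vanish when two positions
coincide, and all operators are compressed to this subspace.

A \emph{charge} $Q$ is given by operators $q_j$ on $\Hil_j$, $j\ge1$, and acts
on $\Hil_n$ as
\[
Q=\sum_{\emptyset\ne I\subset\{1,\dots,n\}}q_{|I|}^{I},
\]
where $q_{|I|}^I$ is $q_{|I|}$ acting on the particles in $I$. This is the
normal-ordered expansion of an extensive observable that conserves the
particle number. We require that all $q_j$ commute with a fixed subgroup of
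translations of finite index, and that their kernels satisfy
\begin{equation}\label{decay}
\|q_j(X,Y)\|\le C_{j,\mu}\,e^{-\mu\diam(X\cup Y)}\quad\text{for all }\mu>0.
\end{equation}
No uniformity in $j$ is assumed. The charge is \emph{local} if all kernels
vanish when $\diam(X\cup Y)$ exceeds some constant. It is \emph{conserved} if
$QH=HQ$ on every $\Hil_n$, and \emph{trivial} if it is a linear combination of
$H$ and the flavor generators $\sum_xc^*_{x,\alpha}c_{x,\beta}$. We prove the
following.

\begin{theorem}\label{main}
Let $v\ne0$. Then every conserved charge is trivial, unless $d=1$,
$\supp t=\{\pm1\}$, and one of the following holds:
\begin{enumerate}
\item[\rm(E1)] the particles are impenetrable and $v(x)=0$ for $|x|\ge2$;
\item[\rm(E2)] the particles are fermions with $M=2$ and $v(x)=0$ for $x\ne0$.
\end{enumerate}
In these two cases there is a nontrivial local conserved charge whose density
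involves three consecutive sites.
\end{theorem}

Case (E1) is the XXZ chain, with a frozen sequence of flavors if $M\ge2$, and
(E2) is the Hubbard chain. No coupling is assumed small or generic. The theorem
covers the $t$--$t'$ and extended Hubbard models, the $SU(M)$ Hubbard models
and the extended Bose--Hubbard models on every Bravais lattice. Through
hard-core bosons it also covers spin-$1/2$ XXZ magnets with couplings of any
finite range. For $d\ge2$ we show in addition that a conserved charge decaying
faster than every power has a trivial one-body part (Theorem \ref{slow}).
Thus none of the higher charges of the free gas can be dressed into such a
charge at any nonzero coupling.

There are some limits to the statement. Unlike \cite{Fu,SS}, we do not treat
operators that change the particle number, such as the $\eta$-pairing operator,
and we do not seek the optimal size of a periodic box (Remark \ref{torus}).
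For charges with a fixed exponential rate of decay our result is only partial.

The strategy is that of Coleman and Mandula \cite{CM}: an additive conservation
law constrains every collision whose amplitude is nonzero. To see that the
amplitudes do not vanish, we continue them to large complex energy, where an
extreme site of the potential dominates. This complex Born approximation was
used for lattice inverse scattering by Isozaki and Korotyaev \cite{IK} and by
Ando \cite{An}. For $d\ge2$ we are led to the collisional invariants studied by
Spohn \cite{Sp}. For nearest-neighbor hopping on a chain we need three
particles, and we prove that a single nontrivial charge forces the Bethe
ansatz to hold there. In one case we displace wave packets by the charge, an
idea of Shankar and Witten \cite{SW} and Parke \cite{Pa}. The only result that
we quote from these papers is the existence of the three-site charges in (E1)
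and (E2).

Section 2 shows that a conserved charge is determined by its one-body part.
Section 3 derives the conservation law for two-particle collisions, and
Section 4 combines it with analytic continuation. Three-particle collisions are
studied in Section 5. The proof of Theorem \ref{main} is completed in
Section 6, and Section 7 deals with slower decay. Two lemmas of Section 5 are
proved in the appendices.

\section{Many-particle operators on the lattice}

\subsection{Preliminaries}

Let $\T$ be the unit circle. Products in $(\C\setminus\{0\})^d$ are taken
componentwise, and $z^x=z_1^{x_1}\cdots z_d^{x_d}$. For $f(z)=\sum f_az^a$ we
put $(f(T)u)(x)=\sum f_au(x+a)$. The one-body part of $H$ is $\eps(T)$, where
\[
\eps(z)=\sum_at(a)z^a.
\]

We speak of an \emph{almost local charge} if \eqref{decay} is replaced by
decay faster than every power of $\diam(X\cup Y)$. A charge acts by absolutely
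convergent sums on exponentially bounded functions, and an almost local charge
acts on bounded functions. Since $QH=HQ$ is an identity between kernels, it
remains valid on these functions.

For $\kappa\in\T^d$, let $\Hil_n(\kappa)$ be the space of $n$-particle
functions with $u(X+a)=\kappa^au(X)$ that are square summable modulo
translations. Here $X+a=(x_1+a,\dots,x_n+a)$. The operator $H$ is bounded and
self-adjoint on $\Hil_n(\kappa)$. We call $u$ \emph{tight} if
$e^{\mu\diam X}u(X)$ is bounded for every $\mu$.

For $n=2$ we write $\kappa=\sigma^2$ and $u=\sigma^{x_1+x_2}f(x_1-x_2)$. Then
$H$ acts on $f$ as
\begin{equation}\label{rel}
h=e(T)+v,\qquad
e(\zeta)=\eps(\sigma\zeta)+\eps(\sigma/\zeta)=\sum_ae_a\zeta^a,
\end{equation}
where the coefficients $e_a=e_{-a}=t(a)\sigma^a+t(-a)\sigma^{-a}$ are real.

\begin{lemma}\label{char}
A conserved almost local charge $Q$ is a finite sum of conserved almost local
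charges $Q_\varpi$, $\varpi\in\T^d$, with the same decay as $Q$, whose kernels
satisfy $q_j(X+a,Y+a)=\varpi^aq_j(X,Y)$. If $\varpi\ne1$, the one-body part of
$Q_\varpi$ is zero.
\end{lemma}

\begin{proof}
Decompose $Q$ under the finite abelian group through which translations act
on it. The one-body part of $Q_\varpi$ maps $z^x\xi$ to $(\varpi z)^xq(z)\xi$
for $\xi\in\C^M$, with $q$ continuous on $\T^d$. Conservation gives
$(\eps(\varpi z)-\eps(z))q(z)=0$. If $q\ne0$, the first factor vanishes
identically. Then $\varpi^a=1$ on $\supp t$, and so $\varpi=1$.
\end{proof}

\subsection{Unique continuation}

Fix $\gamma\in\Z^d$ such that $x\mapsto\gamma\cdot x$ is injective on
$\supp t\cup\supp v\cup\{0\}$. Let $m$ maximize it on $\supp t$, and put
$\rho=\gamma\cdot m\ge1$. For a configuration $X$, let
$\ell_1\ge\dots\ge\ell_n$ be the heights $\gamma\cdot x_j$ in decreasing order.
The next lemma is a many-particle form of a familiar argument for discrete
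Schr\"odinger operators; compare \cite{Ve}.

\begin{lemma}\label{UC}
Let $\Phi(X)=\sum c_j\ell_j$, where $\sum c_j=0$ and $c_1>|c_j|$ for $j\ge2$.
If $u$ is tight and $(H-\lambda)u=0$ on $\{\Phi>L\}$, then $u=0$ on
$\{\Phi>L-c_1\rho\}$.
\end{lemma}

\begin{proof}
Let $X$ be an allowed configuration with $\Phi(X)>L-c_1\rho$. Move a highest
particle by $m$ and call the result $Y$. This creates no coincidence, and
$\Phi(Y)=\Phi(X)+c_1\rho>L$. The equation at $Y$ contains the term
$t(-m)u(X)$. We compare $X$ with the other configurations $Y'$ in that
equation.

If $Y'=Y$, or if $Y'$ arises from a hop $a\ne-m$ of the same particle, then
$\Phi(Y')\ge\Phi(X)+c_1$. A hop of another particle does not change
$\ell_1(Y)$, and it changes the vector $(\ell_2,\dots,\ell_n)$ by at most
$\rho$ in the $1$-norm. In all cases $\Phi(Y')\ge\Phi(X)+\delta$, where
$\delta=c_1-\max_{j\ge2}|c_j|>0$. Hence $N(s)=\sup_{\Phi\ge s}\|u\|$ satisfies
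\begin{equation}\label{iter}
N(s)\le C(|\lambda|+n^2)\,N(s+\delta),\qquad s>L-c_1\rho,
\end{equation}
with $C$ depending only on $t$ and $v$. Since $\Phi$ is bounded by a multiple
of the diameter, $N$ decays faster than every exponential. Iterating
\eqref{iter} gives $N(s)=0$.
\end{proof}

\begin{lemma}\label{noeig}
$H$ has no tight eigenfunction in $\Hil_n(\kappa)$ if $n\ge3$, or if $n=2$ and
$e_m\ne0$.
\end{lemma}

\begin{proof}
For $n\ge3$ use Lemma \ref{UC} with $\Phi=2\ell_1-\ell_2-\ell_3$ and any $L<0$.
For $n=2$ and $\gamma\cdot x\ge0$, the equation $(h-\lambda)f=0$ at $x+m$
expresses $e_mf(x)$ through values of $f$ at heights at least
$\gamma\cdot x+1$. The same iteration gives $f(x)=0$. The exchange symmetry
takes care of $\gamma\cdot x<0$.
\end{proof}

\subsection{Charges without a one-body part}

\begin{prop}\label{reduce}
A conserved charge with $q_1=0$ is zero.
\end{prop}

\begin{proof}
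By Lemma \ref{char} we may assume $Q=Q_\varpi$. Suppose that $n\ge2$ is the
least index with $q_n\ne0$. Then $Q=q_n$ on $\Hil_n$. By \eqref{decay}, $q_n$
induces Hilbert--Schmidt operators
$K(\kappa):\Hil_n(\kappa)\to\Hil_n(\varpi\kappa)$ which intertwine $H$, and the
range of $K(\kappa)^*$ consists of tight functions.

The kernel $\sum_a\kappa^aq_n(X,Y+a)$ of $K(\kappa)$ is real-analytic in
$\kappa$ and not identically zero. So we can choose $\kappa$ with
$K(\kappa)\ne0$ and $e_m\ne0$. A nonzero eigenvalue of $K(\kappa)^*K(\kappa)$
has a finite-dimensional eigenspace, which is invariant under $H$ and consists
of tight functions. This contradicts Lemma \ref{noeig}.
\end{proof}

\section{Two-particle scattering amplitude}

In Sections 3--5 we assume that $v\ne0$ and that $Q$ is conserved,
self-adjoint and translation invariant. Its one-body part is $q(T)$, where
$q(z)$ is a Hermitian matrix for $z\in\T^d$. The function $q$ is smooth if $Q$
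is almost local, and holomorphic on $(\C\setminus\{0\})^d$ under \eqref{decay}.

\subsection{Scalar channels}

We compress $Q$ to subspaces that reduce $H$, which we label by
$\theta\in\{0,1,-1\}$. The compressions still commute with $H$.

Let $M\ge2$ and let $\xi,\xi'\in\C^M$ be orthonormal. The states with one
particle of flavor $\xi$ and one of flavor $\xi'$ correspond to scalar
functions $f$ without symmetry. This is the channel $\theta=0$. For fixed
$\sigma\in\T^d$, the compression of $Q$ is
\[
B=g(T)+F,\qquad
g(\zeta)=\langle\xi,q(\sigma\zeta)\xi\rangle
+\langle\xi',q(\sigma/\zeta)\xi'\rangle.
\]
The kernel $F(x,y)$ contains $q_2$ and the effect of the hard core, if there is
one. It decays in $|x|+|y|$ faster than every power, and faster than every
exponential under \eqref{decay}.

If $q$ is scalar, then $g(\zeta)=q(\sigma\zeta)+q(\sigma/\zeta)=g(1/\zeta)$, and
we use one further channel, the \emph{parity channel}. For fermions with $M=1$
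it is the space of odd functions $f$, with $\theta=-1$. Otherwise it is the
space of even functions, with $\theta=1$. This is the whole two-particle space
for bosons with $M=1$, and a part of the channel $\theta=0$ for $M\ge2$. Note
that $v(0)=0$ whenever $\theta=-1$.

\subsection{The conservation law}

Let $G(\lambda)=(e(T)-\lambda)^{-1}$, and let $G_v(\lambda)$ be its compression
to $\supp v$. With the convention $1/\infty=0$ we define the finite matrix
\[
\tau(\lambda)=\bigl(v^{-1}+G_v(\lambda)\bigr)^{-1}.
\]
It exists for $\lambda\notin\R$, because $G_v(\lambda)$ then has a definite
imaginary part. Put $\varphi_\zeta(x)=\zeta^x+\theta\zeta^{-x}$. For
$e(\omega)=e(\zeta)=\lambda$, the scattering amplitude is
\[
A(\omega,\zeta)=\sum_{x,y\in\supp v}
\varphi_\omega(x)\,\tau(\lambda;x,y)\,\varphi_\zeta(y).
\]

Near a real number that is not a critical value of $e|_{\T^d}$, the coarea
formula represents $G(\lambda;x,y)$ as a Cauchy integral whose density has
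$C^1$ norm $O(1+|x-y|)$ locally. So the kernel extends continuously from the
upper half-plane, with the same bound. We call such a real $\lambda$
\emph{regular} if, in addition, $v^{-1}+G_v(\lambda+i0)$ is invertible and
$\lambda$ is not an eigenvalue of $h$. We then define $A$ by means of
$\tau(\lambda+i0)$.

\begin{lemma}\label{law}
Let $e(\omega)=e(\zeta)=\lambda$. Then
\[
\bigl(g(1/\omega)-g(\zeta)\bigr)A(\omega,\zeta)=0
\]
in each of the following cases:
\begin{enumerate}
\item $Q$ satisfies \eqref{decay} and $\lambda\notin\R$;
\item $Q$ is almost local, $\omega,\zeta\in\T^d$, and $\lambda$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_\zeta$, $\nu=g(\zeta)$ and
$\psi=\varphi-G\tau\varphi$. We show that
\begin{equation}\label{div}
(g(T)-\nu)\tau\varphi=(e(T)-\lambda)F\psi.
\end{equation}
The lemma follows on multiplying by $\varphi_\omega$ and summing over $\Z^d$.

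On $\supp v$ we have $\psi=v^{-1}\tau\varphi$. Hence $\psi$ respects the hard
core and $(h-\lambda)\psi=0$. In the first case,
\[
(B-\nu)\psi=F\psi-(g(T)-\nu)G\tau\varphi
\]
is square summable and is annihilated by $h-\lambda$. It is therefore zero, and
applying $e(T)-\lambda$ gives \eqref{div}.

In the second case, define $\psi_\delta$ by taking $G$ and $\tau$ at
$\lambda+i\delta$. Then $(h-\lambda-i\delta)\psi_\delta=-i\delta\varphi'$, where
$\varphi'$ is $\varphi$ with its value at $0$ deleted if $v(0)=\infty$. Both
$(B-\nu)\varphi'$ and $\chi_\delta=(B-\nu)\psi_\delta$ are square summable.
Since $\lambda$ is not an eigenvalue, the spectral theorem gives
\[
\chi_\delta=-i\delta(h-\lambda-i\delta)^{-1}(B-\nu)\varphi'\longrightarrow0
\qquad(\delta\downarrow0).
\]
Now let $\delta\downarrow0$ in the identity
\[
(g(T)-\nu)\tau(\lambda+i\delta)\varphi
=(e(T)-\lambda-i\delta)(F\psi_\delta-\chi_\delta).
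\]
By dominated convergence $F\psi_\delta\to F\psi$, and we obtain \eqref{div}.
\end{proof}

\section{Analytic continuation}

\subsection{Nonvanishing of the amplitude}

For $s\in\C\setminus\{0\}$ we write
$s^\gamma=(s^{\gamma_1},\dots,s^{\gamma_d})$.

\begin{lemma}\label{born}
Fix a channel and $\eta\in\T^d$. For $(\sigma,\zeta_0)$ in a dense open subset
of $\T^{2d}$, the following holds both as $s\to\infty$ and as $s\to0$. If
$\zeta=\zeta_0s^\gamma$, $\omega/\zeta\to\eta$ and
$e(\omega)=e(\zeta)\notin\R$, then eventually $A(\omega,\zeta)\ne0$.
\end{lemma}

\begin{proof}
Let $e_m\ne0$ and $s\to\infty$, so that
$\lambda=e(\zeta)\sim e_m\zeta_0^ms^\rho$. From
$G_v(\lambda)=-\lambda^{-1}I+O(\lambda^{-2})$ we obtain
\[
\tau(\lambda;x,y)=v(x)\delta_{xy}+O(\lambda^{-1}).
\]
The only exception is $\tau(\lambda;0,0)=-\lambda+O(1)$ when $v(0)=\infty$, as
one sees from the Schur complement of the entry at the origin.

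Let $x_*$ maximize $\gamma\cdot x$ on $\supp v$. Then
\begin{equation}\label{asym}
A(\omega,\zeta)=k_1v(x_*)(\omega\zeta)^{x_*}(1+o(1))-k_2\lambda(1+o(1)).
\end{equation}
The first term is omitted if $v(x_*)=\infty$, and the second is omitted unless
$v(0)=\infty$. Here $k_2=(1+\theta)^2$, while $k_1=1+\theta^2$ if $x_*\ne0$ and
$k_1=k_2$ if $x_*=0$. These constants are nonzero whenever they occur.

The coefficient of the highest power of $s$ in \eqref{asym} is a trigonometric
polynomial in $(\sigma,\zeta_0)$. It is not identically zero even when both
terms contribute, because the first does not depend on $\sigma$ and $e_m$ does.
This proves the claim for $s\to\infty$. For $s\to0$, replace $m$ and $x_*$ by
$-m$ and $-x_*$.
\end{proof}

\begin{lemma}\label{real}
In each channel, the points $(\sigma,\zeta)\in\T^{2d}$ for which $e(\zeta)$ is
regular and $A(\zeta,\zeta)\ne0$ are dense.
\end{lemma}

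\begin{proof}
Take $(\sigma,\zeta_0)$ as in Lemma \ref{born} with $\eta=1$. The Laurent
polynomial $E(s)=e(\zeta_0s^\gamma)$ is nonconstant and real on $\T$. The
function $e|_{\T^d}$ has finitely many critical values. Away from them, the
zeros of $\det(v^{-1}+G_v(\lambda+i0))$ are nowhere dense, by the reflection
principle. Hence arbitrarily close to $1$ there is an arc $\Gamma\subset\T$ on
which $E'\ne0$ and $E$ avoids both the critical values and these zeros.

Let $\Omega$ be the component of $\{s\ne0;\ \Im E(s)>0\}$ adjacent to $\Gamma$.
By the maximum principle, $\Omega$ accumulates at $0$ or at $\infty$. The
function $A(\zeta_0s^\gamma,\zeta_0s^\gamma)$ is holomorphic on $\Omega$ and
continuous up to $\Gamma$, and by Lemma \ref{born} it is not identically zero.
So it is nonzero on a subarc of $\Gamma$. On that subarc we can also avoid the
countably many eigenvalues of $h$.
\end{proof}

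\subsection{Collisional invariants}

\begin{prop}\label{scalar}
If $Q$ is almost local, then $q(z)-q(1)$ is a multiple of the identity for
every $z\in\T^d$.
\end{prop}

\begin{proof}
Let $M\ge2$. Lemmas \ref{law} and \ref{real} give $g(1/\zeta)=g(\zeta)$ in the
channel $\theta=0$. The pair $(\sigma\zeta,\sigma/\zeta)$ is arbitrary, so
$\langle\xi,q\xi\rangle-\langle\xi',q\xi'\rangle$ is constant. Thus
$q(z)-q(1)$ has equal diagonal entries in every orthonormal basis.
\end{proof}

After subtracting flavor generators, we may assume from now on that $q$ is
scalar.

\begin{prop}\label{high}
If $d\ge2$ and $Q$ is almost local, then $q$ is a linear combination of $\eps$
and $1$.
\end{prop}

\begin{proof}
We use the parity channel. At a point given by Lemma \ref{real}, the level set
of $e$ is a smooth hypersurface, and $A(\omega,\zeta)\ne0$ for nearby $\omega$
on it. By Lemma \ref{law}, $g$ is locally constant on this hypersurface. Write
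$z=e^{ik}$ and take gradients in $k\in\R^d$. By continuity,
\[
\bigl(\nabla q(k)-\nabla q(k')\bigr)\wedge
\bigl(\nabla\eps(k)-\nabla\eps(k')\bigr)=0\quad\text{for all }k,k'.
\]
So the first difference is a multiple $\alpha(k,k')$ of the second whenever the
second is nonzero. If three values of $\nabla\eps$ are not collinear, summing
around the triangle shows that the three multiples agree.

Such a triangle exists. Indeed, if $p\cdot\nabla\eps$ is constant, then
$p\cdot a=0$ on $\supp t$, and so $p=0$. Fix one triangle, with common multiple
$\alpha$. Every value of $\nabla\eps$ forms a nondegenerate triangle with one
of its sides. Hence $\nabla q-\alpha\nabla\eps$ is constant, and the constant is
zero by periodicity.
\end{proof}

\begin{prop}\label{long}
If $d=1$, $R=\max\supp t\ge2$ and $Q$ satisfies \eqref{decay}, then $q$ is a
linear combination of $\eps$ and $1$.
\end{prop}

\begin{proof}
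Take $\gamma=1$, $\eta=e^{2\pi i/R}$ and the parity channel. For $e_R\ne0$ and
large $\zeta$, the $2R$ roots of $e(\omega)=e(\zeta)$ are $\omega_j^{\pm1}$,
where $\omega_j/\zeta\to\eta^j$. By Lemmas \ref{law} and \ref{born}, the
polynomial identity
\[
\prod_{e(\omega)=e(\zeta)}(Z-g(\omega))=(Z-g(\zeta))^{2R}
\]
holds for a dense set of $\sigma\in\T$ and, for each of them, an open set of
$\zeta$. Its coefficients are holomorphic on the connected set
$\{(\sigma,\zeta)\in(\C\setminus\{0\})^2;\ e_R\ne0\}$, so it holds on all of
this set. In other words, if $t(R)(yz)^R+t(-R)\ne0$, then
\begin{equation}\label{four}
\eps(uy)+\eps(z/u)=\eps(y)+\eps(z)\ \Longrightarrow\
q(uy)+q(z/u)=q(y)+q(z).
\end{equation}

For fixed $z$ and $y\to\infty$, the implicit function theorem gives a
holomorphic solution $u(y,z)\to\eta$ of the first equation. Put $D=z\,d/dz$.
We differentiate both equations of \eqref{four} in $z$ and eliminate the
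derivative of $u$:
\begin{align*}
&\bigl(Dq(uy)-Dq(z/u)\bigr)\bigl(D\eps(z)-D\eps(z/u)\bigr)\\
&\qquad=\bigl(D\eps(uy)-D\eps(z/u)\bigr)\bigl(Dq(z)-Dq(z/u)\bigr).
\end{align*}
Since $\supp t\not\subset R\Z$, the function $D\eps$ is not invariant under
$z\mapsto\eta z$. Divide by $D\eps(uy)$ and note that $uy$ fills a neighborhood
of $\infty$. It follows that $Dq/D\eps$ has a finite limit $\alpha_\infty$ at
$\infty$, and that $Dq-\alpha_\infty D\eps$ is invariant under
$z\mapsto\eta z$.

The limit $y\to0$ gives a number $\alpha_0$ with the corresponding properties.
As $D\eps$ is not invariant, $\alpha_0=\alpha_\infty$. Thus
$Dq-\alpha_0D\eps$ is a Laurent series in $z^R$ which is $o(|z|^R+|z|^{-R})$ at
both ends and has no constant term. Hence it is zero.
\end{proof}

\section{Three particles on the chain}

It remains to consider $d=1$ and $\supp t=\{\pm1\}$. The aim of this section is
the following statement.

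\begin{prop}\label{chain}
Let $d=1$ and $\supp t=\{\pm1\}$, and let $Q$ satisfy \eqref{decay}. Unless
{\rm(E1)} or {\rm(E2)} holds, $q$ is a linear combination of $\eps$ and $1$.
\end{prop}

We rescale $H$ and conjugate by a phase $e^{i\phi\sum x_j}$ so that
$\eps(z)=z+1/z$. We also average $Q$ over $U(M)$, which does not change the
scalar function $q$. By Schur's lemma, $Q$ then acts only on the positions when
the flavors are totally symmetric or totally antisymmetric.

Put $r=\max\supp v$. The cases to be treated are:
\begin{enumerate}
\item[(a)] $r\ge2$;
\item[(b)] $r\le1$, $v(0)$ finite, and bosons or fermions with $M\ge3$;
\item[(c)] $r=1$, $v(0)$ finite, and fermions with $M=2$.
\end{enumerate}
Suppose that $q$ is not a combination of $\eps$ and $1$. For
$z=(z_1,z_2,z_3)\in\T^3$, $z_j=e^{ik_j}$, put
\[
\kappa=z_1z_2z_3,\qquad\lambda=\sum\eps(z_j),\qquad\nu=\sum q(z_j).
\]
With primes denoting derivatives in $k$, the functions $1,\eps',q'$ are
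linearly independent. Hence
\begin{equation}\label{jac}
\det\bigl(1,\ \eps'(k_j),\ q'(k_j)\bigr)_{j=1,2,3}\ne0
\end{equation}
on a dense open set, and there $(\kappa,\lambda,\nu)$ are local coordinates. We
call $z$ \emph{generic} if \eqref{jac} holds, the $z_j$ are distinct, and for
each pair of them the rational functions $e_1^2$, $E-W_j$ and $J$ below are
finite and nonzero (apart from the convention $W_0=\infty$).

\subsection{Two-particle solutions}

Consider two particles with momenta $z_1,z_2$ and energy
$E=\eps(z_1)+\eps(z_2)$. In \eqref{rel} we now have
$e_1^2=(1+z_1z_2)^2/(z_1z_2)$. For either parity, the solutions of $hf=Ef$ form
a one-dimensional space. They satisfy $e_1f(j+1)=(E-W_j)f(j)$, where
\begin{equation}\label{W}
W_0=\frac{E+v(0)}2,\qquad W_{j+1}=v(j+1)+\frac{e_1^2}{E-W_j}\quad(0\le j<r).
\end{equation}
For odd functions and for a hard core we put $W_0=\infty$ and start at $j=1$.
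Define
\[
J(z_1,z_2)=z_1^{-1}+z_2-W_r.
\]
For $x_2-x_1\ge r$, the solution $u(x_1,x_2)$ can be normalized to coincide with
\[
u^0(x_1,x_2)=J(z_1,z_2)z_1^{x_1}z_2^{x_2-r}-J(z_2,z_1)z_2^{x_1}z_1^{x_2-r}.
\]
Indeed, $u^0$ solves the free equation and satisfies
\begin{equation}\label{bc}
u^0(x+1,x+r)+u^0(x,x+r-1)=W_r\,u^0(x,x+r),
\end{equation}
which is equivalent to the above relation at $j=r$.

The charge preserves the one-dimensional solution space. Looking at large
$x_2-x_1$, we find
\begin{equation}\label{two}
Qu=(q(z_1)+q(z_2))\,u.
\end{equation}
If $r\ge1$, we may subtract the equations for $u$ and $u^0$ at distance $r$.
For $\delta=u-u^0$ this gives
\begin{equation}\label{delta}
\begin{split}
-v(r)u^0(x,x+r)&=\delta(x+1,x+r)+\delta(x,x+r-1)\\
&=(1+z_1z_2)\,\delta(x,x+r-1).
\end{split}
\end{equation}

\subsection{The Bethe ansatz}

In cases (a) and (b) we work with scalar functions of three positions. In (a)
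we give all particles the same flavor. In (b) we use symmetric functions; for
fermions they come with a totally antisymmetric flavor vector.

For $x_1\le x_2\le x_3$ put $a=x_2-x_1$ and $b=x_3-x_2$. For a permutation
$\pi$ write $w_j=z_{\pi(j)}$, and define
\[
\psi^0(X)=\sum_\pi C_\pi\,w_1^{x_1}w_2^{x_2-r}w_3^{x_3-2r},\qquad
C_\pi=\sgn\pi\prod_{i<j}J(w_i,w_j).
\]
Grouping the terms in pairs, we can write $\psi^0$ as a combination of functions
$u^0(x_1,x_2)$ times plane waves in $x_3$. Replacing each $u^0$ by $u$ gives a
function $\psi^{12}=\psi^0+\delta^{12}$. It solves the eigenvalue equation in
which only particles $1$ and $2$ interact, and $\delta^{12}=0$ for $a\ge r$.
In the same way we define $\psi^{23}=\psi^0+\delta^{23}$, with $\delta^{23}=0$
for $b\ge r$. Put
\[
\psi=\psi^0+\delta^{12}+\delta^{23}\qquad(x_1\le x_2\le x_3).
\]
In the antisymmetric and hard-core cases we set $\psi=0$ at coincidences; this
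changes only values with $a,b<r$. We extend $\psi$ to $\Z^3$ by symmetry or
antisymmetry.

\begin{lemma}\label{bethe}
For a dense set of generic $z\in\T^3$ there is a function $\chi$, vanishing
unless $a,b<r$, such that $(H-\lambda)(\psi-\chi)=0$.
\end{lemma}

\begin{proof}
We have $\psi=\psi^{12}$ for $b\ge r$ and $\psi=\psi^{23}$ for $a\ge r$. Hence
$f_z=(H-\lambda)\psi$ vanishes unless $a,b\le r$.

The function $(Q-\nu)\psi$ is tight. To see this, let $b\ge a$ be large; the
case $a\ge b$ is the same. The bounded functions $\psi$ and $\psi^{12}$ agree
within distance $(b-r)/4$ of $X$. By \eqref{two}, $\psi^{12}$ is an
eigenfunction of $\sum_jq_1^{\{j\}}+q_2^{\{1,2\}}$ with eigenvalue $\nu$. All
other contributions to $(Q-\nu)\psi(X)$ are superexponentially small in $b$,
by \eqref{decay}.

Fix $\kappa$ and $\lambda$, and let $\mathcal T$ be the space of tight functions
in our scalar part of $\Hil_3(\kappa)$. The charge acts on the vector space
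$\mathcal T/(H-\lambda)\mathcal T$. Since
\[
(Q-\nu)f_z=(H-\lambda)(Q-\nu)\psi,
\]
the class of $f_z$ is either zero or an eigenvector with eigenvalue $\nu$. All
the $f_z$ lie in one space of dimension at most $(r+1)^2$, and eigenvectors with
different eigenvalues are independent. So the class is zero for all but
finitely many values of $\nu$. As $(\kappa,\lambda,\nu)$ are local coordinates,
we have $f_z=(H-\lambda)\chi$ with $\chi\in\mathcal T$ for a dense set of $z$.

Finally, apply Lemma \ref{UC} with $\gamma=1$, $\Phi=b+\beta a$ and
$L=(1+\beta)r$, where $0<\beta<1/(r+1)$. The weights are $(1,\beta-1,-\beta)$,
and we obtain $\chi=0$ for $b\ge r$. With $\gamma=-1$ we obtain $\chi=0$ for
$a\ge r$.
\end{proof}

The equations near the corner $a=b=r$ overdetermine $\chi$. We compute the
resulting conditions in Appendix A. For $r=0$ this is the obstruction of Choy
and Haldane \cite{CH}.

\begin{lemma}\label{corner}
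If $\chi$ as in Lemma \ref{bethe} exists, then
\begin{align}
\sum_\pi C_\pi\Bigl(\frac{w_1w_2}{1+w_1w_2}-\frac1{1+w_2w_3}\Bigr)&=0
&&(r\ge2),\label{r2}\\
\sum_\pi C_\pi\Bigl(\frac{(2v(1)+w_3^{-1})w_1w_2}{1+w_1w_2}
-\frac{2v(1)+w_1}{1+w_2w_3}\Bigr)&=0&&(r=1),\label{r1}\\
\det\bigl(1,\ z_j,\ z_j^{-1}\bigr)_{j=1,2,3}&=0&&(r=0).\label{r0}
\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{chain} in cases {\rm(a)} and {\rm(b)}]
Equation \eqref{r0} is false for distinct $z_j$. Let $r\ge1$. The left side of
\eqref{r2} or \eqref{r1} is rational in $z$ and vanishes on a dense subset of
$\T^3$, so it vanishes identically. We evaluate it at $z=(s^2,s^3,s^4)$ with
$s\to\infty$.

For the pair $z_i,z_j$ with $i<j$ we have $E\sim z_j$ and $e_1^2\sim z_iz_j$.
By induction, \eqref{W} gives $W_l=O(z_i)$ for $1\le l\le r$. Hence
\[
J(z_i,z_j)\sim z_j,\qquad J(z_j,z_i)=O(z_i).
\]
Thus $C_{\rm id}\sim z_2z_3^2$, and $C_\pi=o(C_{\rm id})$ for all other $\pi$.
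For every $\pi$, the bracket tends to $1$ in \eqref{r2} and to $2v(1)\ne0$ in
\eqref{r1}. So the sum is nonzero for large $s$, a contradiction.
\end{proof}

\subsection{The Yang--Baxter equation}

In case (c) both parities enter. Let $J_+$ and $J_-$ be the functions $J$ for
even and odd parity, and put
\[
s_\pm(z,w)=-\frac{wJ_\pm(w,z)}{zJ_\pm(z,w)}.
\]
Let $P_j$, $j=1,2$, be minus the exchange of the factors $j$ and $j+1$ of
$(\C^2)^{\otimes3}$, and define
\[
S_j(z,w)=s_+(z,w)\frac{1+P_j}2+s_-(z,w)\frac{1-P_j}2.
\]
Then $S_j(w,z)S_j(z,w)=1$. For every flavor vector $\xi$, the pair $j,j+1$ has
a joint eigenfunction of $H$ and $Q$ which equals
\begin{equation}\label{pair}
z^{x_j}w^{x_{j+1}}\xi+w^{x_j}z^{x_{j+1}}S_j(z,w)\xi\qquad(x_j<x_{j+1}).
\end{equation}
The following consequence of \eqref{jac} is proved in Appendix B.

\begin{lemma}\label{YB}
As rational functions,
\[
S_1(z_2,z_3)S_2(z_1,z_3)S_1(z_1,z_2)=S_2(z_1,z_2)S_1(z_1,z_3)S_2(z_2,z_3).
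\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{chain} in case {\rm(c)}]
Put $V=v(1)\ne0$. Let $w\to\infty$ with $z$ fixed. By \eqref{W}, $W_1=V$ for odd
parity and $W_1\to V+2z$ for even parity. Hence $J_\pm(z,w)\sim w$,
$J_+(w,z)\to-z-V$ and $J_-(w,z)\to z-V$. Therefore the rational function
$\beta=(s_+-s_-)/(s_++s_-)$ is well defined, and
\begin{equation}\label{lim}
\lim_{w\to\infty}\beta(z,w)=z/V.
\end{equation}

The matrix $S_j$ is a scalar multiple of $1+\beta P_j$. Using $P_j^2=1$ and
$P_1P_2P_1=P_2P_1P_2$, we reduce Lemma \ref{YB} to
\[
\bigl(\beta(z_1,z_2)+\beta(z_2,z_3)-\beta(z_1,z_3)\bigr)(P_1-P_2)=0.
\]
Since $P_1\ne P_2$, the scalar factor vanishes. Letting $z_3\to\infty$, we get
$\beta(z_1,z_2)=(z_1-z_2)/V$. This is unbounded as $z_2\to\infty$, contrary to
\eqref{lim}.
\end{proof}

\section{Proof of the main theorem}

Suppose that the model is not one of the two exceptions, and let $Q$ be a
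conserved charge. Its real and imaginary parts are conserved, so we may assume
that $Q$ is self-adjoint. By Lemma \ref{char}, it has the same one-body part as
its translation invariant component. We apply Proposition \ref{scalar} to this
component, and then Proposition \ref{high}, \ref{long} or \ref{chain}. The
result is $q(z)=\alpha\eps(z)I+q_0$ with a number $\alpha$ and a constant matrix
$q_0$. This is the one-body part of a trivial charge, and by Proposition
\ref{reduce} the two charges coincide.

In the exceptional cases we make $t$ real by conjugating with a phase. In case
(E1) the particles cannot pass each other. On functions of $x_1<\dots<x_n$, the
operator $H$ is the XXZ Hamiltonian tensored with the identity on the flavors,
up to a multiple of the particle number. Let $n_x$ be the occupation number of
the site $x$, and let $h_x$ be the hopping across $\{x,x+1\}$ plus
$v(1)(n_x-\frac12)(n_{x+1}-\frac12)$. The energy current
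$i\sum_x[h_x,h_{x+1}]$ of the XXZ chain is conserved \cite{GM}. In case (E2)
with finite $v(0)$, Shastry's three-site charge is conserved \cite{Sha,GM}. The
one-body parts of both charges contain hopping over distance two, so they are
nontrivial. \qed

\begin{rem}\label{torus}
Let $R_0$ bound the ranges of $t$ and $v$, and consider \eqref{H} on
$(\Z/L\Z)^d$. Suppose that a sum of number-conserving terms, each supported in
a set of diameter at most $k$, commutes with $H$, and that $L>4(k+R_0)$. Extend
the sum periodically to $\Z^d$. Its commutator with $H$ consists of
normal-ordered monomials of diameter at most $k+R_0$, whose coefficients are
the same as in the box. So the extension is a conserved local charge. For an
interacting model that is not exceptional, the sum is therefore trivial up to
an additive constant.
\end{rem}

\section{Charges with slower decay}

For $d\ge2$, superexponential decay was used only in Proposition \ref{reduce}.
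This gives the following partial extension.

\begin{theorem}\label{slow}
Let $d\ge2$ and $v\ne0$, and let $Q$ be a conserved almost local charge.
\begin{enumerate}
\item There is a trivial charge $Q^0$ such that $Q=Q^0$ on $\Hil_1$.
\item If \eqref{decay} holds for one $\mu>0$ and all $j$, then $Q=Q^0$ on
$\Hil_n$ for all $n<e^{\mu/C}$. Here $C>0$ depends only on $t$ and $v$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement follows from Lemma \ref{char} and Propositions \ref{scalar}
and \ref{high}, as in Section 6.

For the second, let $n\ge2$ be the least index for which $Q\ne Q^0$ on
$\Hil_n$. The proof of Proposition \ref{reduce} yields an eigenfunction of $H$
in some $\Hil_n(\kappa)$ which is $O(e^{-\mu\diam X/2})$. Its eigenvalue is
$O(n^2)$. If $n=2$, we can choose $\kappa$ in the nonempty open set where
$|e_m|>|t(m)|$. In the proof of Lemma \ref{noeig}, each step of the iteration
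then costs a factor $O(n^2)$ and raises $\Phi$, or $\gamma\cdot x$, by at least
$1$. Both functions are bounded by a fixed multiple of the diameter. So the
eigenfunction would vanish if $\mu>C\log n$, with $C$ large enough. Hence
$n\ge e^{\mu/C}$.
\end{proof}

We do not exclude exponentially decaying charges that first become nontrivial
on bound states of at least $e^{\mu/C}$ particles.

\appendix

\section{Proof of Lemma \ref{corner}}

Put $\Psi=\psi-\chi$. For $r\ge1$ consider the configurations
\[
X_0=(0,r-1,2r-2),\quad Y_1=(0,r-1,2r-1),\quad Y_2=(-1,r-1,2r-2),
\]
and $X_1=(0,r,2r-1)$. We have $\Psi=\psi^{12}$ at $Y_1$ and at all its neighbors
except $X_0$ and $X_1$, up to permutations. At these two,
\[
(\Psi-\psi^{12})(X_1)=\delta^{23}(X_1),\qquad
(\Psi-\psi^{12})(X_0)=\delta^{23}(X_0)-\chi(X_0).
\]
Moreover, \eqref{delta} for particles $2$ and $3$ gives
\begin{equation}\label{aux}
v(r)\psi^0(Y_1)+\delta^{23}(X_1)+\delta^{23}(X_0)=0.
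\end{equation}
The second line of \eqref{delta} gives
\begin{equation}\label{val}
\begin{split}
\delta^{12}(Y_1)&=-\frac{v(r)}\kappa\sum_\pi C_\pi\frac{w_1w_2}{1+w_1w_2},\\
\delta^{23}(Y_2)&=-\frac{v(r)}\kappa\sum_\pi C_\pi\frac1{1+w_2w_3}.
\end{split}
\end{equation}

\subsection{The case $r\ge2$}

Since $v(2r-1)=0$, the potential at $Y_1$ is $v(r-1)+v(r)$. Subtracting the
equations for $\Psi$ and $\psi^{12}$ at $Y_1$, we get
\[
v(r)\psi^{12}(Y_1)+\delta^{23}(X_1)+\delta^{23}(X_0)-\chi(X_0)=0.
\]
By \eqref{aux}, $\chi(X_0)=v(r)\delta^{12}(Y_1)$. The reflected computation at
$Y_2$ gives $\chi(X_0)=v(r)\delta^{23}(Y_2)$. Now \eqref{r2} follows from
\eqref{val}.

\subsection{The case $r=1$}

Here the functions are symmetric. Put $V=v(1)$. The potential at $Y_1=(0,0,1)$
is $v(0)+2V$, and the neighbor $X_1$ occurs twice. Hence
\[
2V\psi^{12}(Y_1)+2\delta^{23}(X_1)+\delta^{23}(X_0)-\chi(X_0)=0.
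\]
By \eqref{aux} and the reflected computation,
\[
\chi(X_0)=2V\delta^{12}(Y_1)-\delta^{23}(X_0)
=2V\delta^{23}(Y_2)-\delta^{12}(X_0).
\]
The values $\delta^{12}(X_0)$ and $\delta^{23}(X_0)$ are given by the sums in
\eqref{val} with additional factors $w_3^{-1}$ and $w_1$, respectively. This
proves \eqref{r1}.

\subsection{The case $r=0$}

Now $\chi=0$, and $\psi=\psi^0$ for $x_1\le x_2\le x_3$. Put $U=v(0)\ne0$. Let
$T_j$ be the shift in $x_j$ and $D_j=T_j-T_j^{-1}$. By \eqref{bc},
\[
(D_1-D_2)\psi^0=(D_2-D_3)\psi^0=U\psi^0\quad\text{at the origin}.
\]
Together with the free equation for $\psi^0$, this gives
\[
(H-\lambda)\psi(0)=(3T_3+3T_1^{-1}+3U-\lambda)\psi^0(0)
=\tfrac12\bigl(\lambda-3\eps(T_2)\bigr)\psi^0(0).
\]
With $d_j=z_j-z_j^{-1}$ we have $J(z_i,z_j)=(d_j-d_i-U)/2$. The coefficients
$C_\pi$ of the identity and of the reversal add up to
\[
\tfrac14\prod_{i<j}(d_j-d_i)+\tfrac12U^2(d_3-d_1).
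\]
The other two pairs are obtained by cyclic permutation, which leaves the
product unchanged. Summing, we find
\[
(H-\lambda)\psi(0)=-\tfrac34U^2\sum_{\rm cyclic}(d_3-d_1)\,\eps(z_2).
\]
This is a nonzero multiple of the determinant in \eqref{r0}. \qed

\section{Proof of Lemma \ref{YB}}

We carry a wave packet around a large circle under the two-parameter unitary
group $e^{-i(y_1H+y_2Q)}$ on $\Hil_3$.

Fix a generic point $k^0$, and let $\xi(k)$ be a smooth function with values in
$(\C^2)^{\otimes3}$, supported in a small neighborhood $\mathcal N$ of $k^0$.
For $y\in\R^2$ put
\[
p_j(y)=y_1\eps'(k_j^0)+y_2q'(k_j^0).
\]
By \eqref{jac}, $y\mapsto p(y)$ is an isomorphism onto $\R^3$ modulo $(1,1,1)$.
As $y$ runs once around the circle $|y|=L$, the order of $p_1,p_2,p_3$
therefore changes six times, alternately in the first two and in the last two
places.

Choose points $y^{(0)},\dots,y^{(6)}=y^{(0)}$ between these changes, in
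directions independent of $L$, starting with the order $p_1<p_2<p_3$. Let
$\pi_l$ be the order at $y^{(l)}$. Put $\xi_0=\xi$. If the change between
$y^{(l)}$ and $y^{(l+1)}$ is in the places $j,j+1$, put
\[
\xi_{l+1}=S_j(z_{\pi_l(j)},z_{\pi_l(j+1)})\,\xi_l.
\]
Let $u_{l,k}$ be the corresponding function \eqref{pair} with flavor vector
$\xi_l(k)$, multiplied by the plane wave of the remaining particle. On the arc
from $y^{(l)}$ to $y^{(l+1)}$ define
\[
\Psi_l(y)=\mathcal A\int e^{-i(y_1\lambda+y_2\nu)}u_{l,k}\,dk,
\]
where $\mathcal A$ is the antisymmetrization.

On each of the sets $x_j<x_{j+1}$, $x_j=x_{j+1}$ and $x_j>x_{j+1}$, the function
$u_{l,k}$ is a sum of plane waves with coefficients smooth in $k$. We integrate
by parts in $k$. Given $\delta>0$, if $\mathcal N$ is small enough, each plane
wave contributes $O(L^{-\infty})$ in $\ell^2$ outside the region where, for
each $i$, the coordinate carrying $k_i$ is within $\delta L$ of $p_i(y)$. For
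small $\delta$ this has two consequences.

First, throughout the arc the remaining particle stays at a distance of order
$L$ from the pair. The terms of $H$ and $Q$ that couple it to the pair thus
contribute $O(L^{-\infty})$, and $u_{l,k}$ is an exact eigenfunction of the
other terms. Hence
\[
i\partial_{y_1}\Psi_l=H\Psi_l+O(L^{-\infty}),\qquad
i\partial_{y_2}\Psi_l=Q\Psi_l+O(L^{-\infty}).
\]
Since $H$ and $Q$ commute, $e^{i(y_1H+y_2Q)}\Psi_l(y)$ is constant along the
arc up to $O(L^{-\infty})$.

Second, at $y=y^{(l)}$ only the wave with the order $\pi_l$ contributes on
$x_1<x_2<x_3$. Up to $O(L^{-\infty})$, the packets of both adjacent arcs are
therefore equal to
\[
2\mathcal A\int e^{-i(y_1\lambda+y_2\nu)}\,\xi_l(k)
\prod_{i}z_{\pi_l(i)}^{x_i}\,dk.
\]

After a full turn, it follows that this expression at $y^{(0)}$, with $\xi_l$
replaced by $\xi_6-\xi_0$, tends to zero as $L\to\infty$. The integral is
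concentrated in $x_1<x_2<x_3$, so by Plancherel's theorem its norm tends to a
positive multiple of $\|\xi_6-\xi_0\|_{L^2}$. Thus $\xi_6=\xi_0$, and the
product of the six matrices is the identity on $\mathcal N$. Since
$S_j(w,z)=S_j(z,w)^{-1}$, this is the asserted equation on $\mathcal N$. Both
sides are rational, so it holds identically. \qed

\end{document}
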